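\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,microtype}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mtheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\tr}{tr}
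\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ram}{Ram}

\title[Arithmetic homology spheres and base change]
{Arithmetic homology spheres, totally geodesic surfaces, and quadratic base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is an open problem whether the arithmetic hyperbolic $3$-manifolds
which are integral homology spheres fall into finitely many
commensurability classes. We prove this for the manifolds which
contain an immersed totally geodesic surface, and for those which admit an
orientation-reversing isometry. We assume neither a congruence condition
nor a bound on the degree of the trace field. Our main result is that
every lattice $\Gamma$ in the commensurability class of a closed arithmetic
manifold of either kind satisfies $\dim H_1(\Gamma,\F_2)\geq cV^\beta-1$.
Here $V$ is the covolume of the norm-one group of a maximal order, and
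$c,\beta>0$ are absolute constants. We also show that the rational homology
spheres in these classes have trace fields of bounded degree. The homology is
produced by base change of Hilbert modular forms. We count the forms by a
mass formula, and use class number bounds which are uniform in the degree
to show that the dihedral ones can be discarded.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

We first fix notation. For a number field $L$ we write $\Delta_L$ for the
absolute value of its discriminant, $h(L)$ for its class number, $R(L)$ for
its regulator, $\Cl(L)$ and $\Cl^+(L)$ for its class group and narrow class
group, and $\A_L$ for its ad\`eles. A \textsf{lattice} will always be a
cocompact arithmetic lattice in $\PGL_2(\C)$, possibly with torsion.
Commensurability is understood up to conjugation by isometries of hyperbolic
$3$-space. Our reference for these groups is \cite{MR}.

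\begin{notation}
\label{not:main}
For a lattice $\Gamma$, set
\begin{align*}
k&:=\text{the invariant trace field of $\Gamma$; it has a single complex place $w_0$,}\\
A&:=\text{the invariant quaternion algebra; it is a division algebra,}\\
 &\qquad\text{ramified at all real places of $k$ and at a set $\Ram_f(A)$ of finite places,}\\
V&:=\text{the covolume of the image of $\OO^1$ in $\PGL_2(\C)$, for $\OO\subset A$ a maximal order.}
\end{align*}
The pair $(k,A)$ and the commensurability class of $\Gamma$ determine each
other. We call the class \textsf{symmetric} if $k$ has a subfield $F$ of
index $2$ and $\Ram_f(A)$ is stable under $\operatorname{Gal}(k/F)$. Then $F$
is totally real, and exactly one of its real places, $v_0$, becomes complex
in $k$. For a symmetric class, set
\begin{align*}
d&:=[F:\Q],\qquad \Delta:=\Delta_F,\qquad t:=\#\big(\Cl^+(F)/\Cl^+(F)^2\big),\\
S&:=\text{the set of primes of $F$ below $\Ram_f(A)$},\qquad D:=\prod_{\p\in S}\Nm\p,\\
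M&:=\frac{2\Delta^{3/2}\zeta_F(2)}{(2\pi)^{2d}}\prod_{\p\in S}\frac{\Nm\p-1}{2},
\quad\text{the \textsf{mass} of $(F,S)$.}
\end{align*}
\end{notation}

\begin{notation}
We write $f\ll g$, or $g\gg f$, if $f\leq Cg$ for an absolute constant $C$.
In particular $C$ does not depend on $d$.
\end{notation}

A class is symmetric if its manifolds contain immersed closed totally
geodesic surfaces, that is, if they are of simplest type. It is also symmetric
if one of them has an orientation-reversing isometry; see Section \ref{sec:deduce}.

We now describe the problem. Long, Maclachlan, and Reid \cite{LMR} proved that
only finitely many commensurability classes of arithmetic Fuchsian groups
contain a group of genus $0$. In dimension $3$ one asks whether only finitely
many arithmetic commensurability classes contain an integral homology sphere;
see \cite{LMR}, \cite{Re}, \cite{Be} for this circle of questions. The spectral
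argument of \cite{LMR} has no known counterpart here. Finiteness theorems are
available under a bound on the rank of the fundamental group (see \cite{BS},
\cite{Ze}), but the rank of a homology sphere can be arbitrarily large. Nor
does largeness of the injectivity radius at most points force any homology
\cite{BD}.

For the Bianchi groups, which are not cocompact, the corresponding question is
the cuspidal cohomology problem. It was solved through work of Rohlfs
\cite{Ro}, Vogtmann \cite{Vog}, and others. In the cocompact case
Labesse--Schwermer \cite{LS}, Clozel \cite{Cl}, and Rajan \cite{Raj} used
functoriality to find \emph{some} congruence subgroup with $b_1>0$. Kionke and
Schwermer \cite{KS} showed that a fixed lattice of simplest type has a tower of
subgroups $\Gamma_i$ in which $b_1$ grows at least like
$[\Gamma:\Gamma_i]^{1/2}$. These results concern deep subgroups in one class.
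To exclude homology spheres one needs homology in \emph{every} lattice of the
class, with bounds which are uniform as $k$ and $A$ vary. We obtain such bounds
for symmetric classes, and they give the following.

\begin{theorem}
\label{thm:spheres}
\begin{enumerate}[\upshape (a)]
\item\label{sph1}
The arithmetic hyperbolic $\Z/2\Z$-homology $3$-spheres which contain an
immersed closed totally geodesic surface, or which admit an
orientation-reversing isometry, lie in finitely many commensurability classes.
\item\label{sph2}
The arithmetic hyperbolic integral homology $3$-spheres whose trace field has a
subfield of index $2$ lie in finitely many commensurability classes.
\item\label{sph3}
Only finitely many pairs $(F,S)$ come from symmetric classes which contain a
rational homology sphere. In particular the invariant trace fields of these
classes have bounded degree.
\end{enumerate}
\end{theorem}

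A single symmetric class can contain infinitely many rational homology spheres
\cite{CD}, \cite{BE}, \cite{FKR}. We do not settle the problem for trace fields
without a subfield of index $2$. Nor do we decide whether the classes in
\eqref{sph3} are finite in number.

Theorem \ref{thm:spheres} follows from a quantitative statement. For a
character $\chi$ of $\Gamma$, let $\C(\chi)$ be the corresponding
one-dimensional module.

\begin{mtheorem}
\label{main}
There are absolute constants $c,\beta>0$ such that the following hold for every
lattice $\Gamma$ in a symmetric class.
\begin{enumerate}[\upshape (a)]
\item\label{main1}
We have $b_1(\Gamma)\geq c\,(\Delta D)^{1/25}-1$.
\item\label{main2}
There is a character $\chi:\Gamma\to\{\pm1\}$ such that
\[
\dim H_1(\Gamma,\F_2)\geq \dim H^1\big(\Gamma,\C(\chi)\big)\geq c\,V^\beta-1 .
\]
If $\Gamma$ lies in the image of the norm-one group of $A$, then $\chi$ is trivial.
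\end{enumerate}
\end{mtheorem}

The cohomology classes come from Hilbert modular forms of weight $2$ over $F$.
We lift these to $k$ and transfer them to $A^\times$. The resulting forms live
on a disconnected ad\`elic quotient, and a dihedral form may vanish on the
component which belongs to $\Gamma$. A nondihedral form never does, as we show
in Section \ref{sec:bc}. For part \eqref{main1}, Sections \ref{sec:bc} and
\ref{sec:mass} lead to the inequality
\begin{equation}
\label{eq:outline}
b_1(\Gamma)\geq \frac{\frac{3}{32}M-E}{t}-1,
\end{equation}
where the correction term $E$ is the number of dihedral forms. Both $E$ and $t$
are controlled by class numbers. For fixed $d$ they are easily seen to be small
compared with $M$. As $d\to\infty$, however, all three quantities may grow only
exponentially in $d$, and the constants matter. We make the comparison in Section
\ref{sec:class}.

Inequality \eqref{eq:outline} does not see the discriminant of $k/F$. For part
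\eqref{main2} we allow the forms over $F$ to ramify at the primes which ramify
in $k$, in such a way that base change removes the ramification up to a quadratic
twist. For Bianchi groups this device appears in Finis--Grunewald--Tirao
\cite{FGT}. Main Theorem \ref{main} is proved in Section \ref{sec:main}, and
Theorem \ref{thm:spheres} in Section \ref{sec:deduce}.

\section{Base change and the cohomology of lattices}
\label{sec:bc}

Until the end of Section \ref{sec:main}, $\Gamma$ is a lattice in a symmetric
class. Let $G$ be the adjoint group over $k$ with $G(k)=A^\times/k^\times$, and
let $G^1$ be the group of elements of reduced norm $1$.

The commensurator of $\Gamma$ in $\PGL_2(\C)$ is $G(k)$ \cite[Sect.~8.4]{MR}, so
$\Gamma\subset G(k)$. Since $\Gamma$ is commensurable with the image of $\OO^1$,
it lies in a compact open subgroup $K=\prod_{w\nmid\infty}K_w$ of the finite
ad\`elic points of $G$ with every $K_w$ maximal compact. For $w\in\Ram_f(A)$ we
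have $K_w=G(k_w)$. For the other finite $w$, the group $K_w$ is the stabilizer
of a vertex or of an unoriented edge in the tree of $\PGL_2(k_w)$.

\subsection{A family of Hilbert modular forms}

\begin{definition}
\label{def:family}
A set $T$ of finite primes of $F$, possibly empty, is \textsf{admissible} if
each $\p\in T$ is odd, ramifies in $k$, lies outside $S$, and has
$\Nm\p\geq400$. We put $N:=\prod_{\p\in T}\Nm\p$. Let $\cA(T)$ be the finite set
of cuspidal automorphic representations $\sigma$ of $\GL_2(\A_F)$, with trivial
central character, such that:
\begin{enumerate}[\upshape (a)]
\item for $v$ real, $\sigma_v$ is the discrete series representation of weight $2$;
\item for $\p\in S$, $\sigma_\p$ is the Steinberg representation;
\item\label{fam3} for $\p\in T$, the Langlands parameter of $\sigma_\p$ has zero
monodromy, and inertia acts on it by $\alpha\oplus\alpha^{-1}$ with $\alpha$ of
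order $4$;
\item $\sigma_\p$ is unramified at all other finite $\p$.
\end{enumerate}
A cuspidal representation $\sigma$ is \textsf{dihedral} if
$\sigma\otimes\eta\cong\sigma$ for some Hecke character $\eta\neq1$. Let $E(T)$
be the number of dihedral members of $\cA(T)$. Let $n(T)$ be the number of
nondihedral members, counted up to twisting by Hecke characters.
\end{definition}

For each place $w$ of $k$ above $T$, choose a ramified quadratic character
$\mu_w$ of $k_w^\times$. At all other places put $\mu_w=1$. Define
\[
\chi_T:\Gamma\longrightarrow\{\pm1\},\qquad \chi_T(\gamma)=\prod_w\mu_w(\nrd\gamma).
\]
This character is trivial if $T=\emptyset$, and also if $\Gamma$ lies in the
image of $G^1(k)$. The purpose of this section is to prove the following.

\begin{theorem}
\label{thm:transfer}
For every admissible $T$ we have $\dim H^1\big(\Gamma,\C(\chi_T)\big)\geq n(T)$.
\end{theorem}

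\subsection{Base change}

For $\sigma\in\cA(T)$, let $\sigma_k$ be its base change to $k$ \cite{La}. It has
trivial central character, and its local parameters are the restrictions of
those of $\sigma$.

\begin{lemma}
\label{lem:bc}
If $\sigma\in\cA(T)$ is nondihedral, then $\sigma_k$ is cuspidal and nondihedral.
If $\sigma_1,\sigma_2\in\cA(T)$ are nondihedral and $\sigma_{1,k},\sigma_{2,k}$
are twists of each other, then so are $\sigma_1,\sigma_2$.
\end{lemma}

\begin{proof}
Let $\omega$ be the quadratic character of $k/F$. A cuspidal representation $\rho$
of $\GL_m(\A_F)$ has cuspidal base change unless $\rho\otimes\omega\cong\rho$.
The only other cuspidal representation with the same base change is
$\rho\otimes\omega$ \cite[Chap.~3, Thms.~3.1, 4.2]{AC}. In particular $\sigma_k$
is cuspidal.

The adjoint lift to $\GL_3$ of a cuspidal representation of $\GL_2$ is cuspidal
exactly when that representation is nondihedral \cite[Sect.~9]{GJ}. Now
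$\Ad\sigma$ has trivial central character, whereas $\Ad\sigma\otimes\omega$ has
central character $\omega$. Hence the base change of $\Ad\sigma$, which is
$\Ad\sigma_k$, is cuspidal. So $\sigma_k$ is nondihedral.

If $\sigma_{1,k}$ and $\sigma_{2,k}$ are twists, then $\Ad\sigma_1$ and
$\Ad\sigma_2$ have the same base change. Comparing central characters gives
$\Ad\sigma_1\cong\Ad\sigma_2$. By \cite[Thm.~4.1.2]{Ram}, cuspidal
representations with isomorphic adjoint lifts are twists of each other.
\end{proof}

Let $\sigma\in\cA(T)$ be nondihedral. By symmetry, $\Ram_f(A)$ consists of
\emph{all} the places above $S$. The representation $\sigma_k$ is Steinberg at
these places, and is the discrete series of weight $2$ at the real places. It
therefore has a Jacquet--Langlands transfer $\sigma'$ to $G(\A_k)$ \cite{JL},
and $\sigma'_w$ is the trivial representation wherever $A$ ramifies. The
component $\sigma'_{w_0}$ is the unitary principal series representation $J$ of
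$\PGL_2(\C)$ attached to the characters $z/|z|$ and $|z|/z$. Its relative Lie
algebra cohomology in degree $1$ is one-dimensional \cite{BW}.

\begin{lemma}
\label{lem:vector}
For every finite $w$ there is a nonzero vector $e_w\in\sigma'_w$ on which $K_w$
acts by $\mu_w\circ\nrd$.
\end{lemma}

\begin{proof}
This is clear for $w\in\Ram_f(A)$. For the other $w$ we claim that
$\sigma'_w\otimes\mu_w$ is unramified. Only the case of $w$ above $\p\in T$ needs
comment. Since $\p$ is odd, the inertia groups of $F_\p$ and $k_w$ each have a
unique quadratic character. The inertia group of $k_w$ is thus the kernel of
$\alpha^2$, and on it $\alpha=\alpha^{-1}=\mu_w$. This proves the claim.

So $\sigma'_w\otimes\mu_w$ is an infinite-dimensional irreducible unramified
representation of $\PGL_2(k_w)$, and we need a $K_w$-fixed vector in it. One
exists if $K_w$ fixes a vertex. Otherwise $K_w$ is generated by the pointwise
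stabilizer of an edge and an involution $\iota$ which reverses that edge. Let
$e\neq0$ be fixed by the stabilizer of one endpoint. Then $e+\iota e$ is fixed by
$K_w$. If it were zero, $e$ would be fixed by the stabilizers of both endpoints,
hence by $\SL_2(k_w)$. This is impossible in an infinite-dimensional irreducible
representation.
\end{proof}

\subsection{Restriction to a component}

The next lemma is a simple case of the analysis of Labesse and Langlands \cite{LL}.

\begin{lemma}
\label{lem:restrict}
Let $\sigma_1,\dots,\sigma_n\in\cA(T)$ be nondihedral, no two of them twists of
each other. Let $\varphi_i\in\sigma_i'$ be nonzero automorphic forms. Then their
pullbacks to $G^1(k)\backslash G^1(\A_k)$ are nonzero and pairwise orthogonal.
\end{lemma}

\begin{proof}
For $g\in G(\A_k)$ put
\[
I_{ij}(g)=\int_{G^1(k)\backslash G^1(\A_k)}\varphi_i(xg)\overline{\varphi_j(xg)}\,dx .
\]
This function is continuous, and left invariant under $G^1(\A_k)$ and $G(k)$.
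Every totally positive element of $k$ is a reduced norm from $A$. Hence $\nrd$
identifies $G(k)G^1(\A_k)\backslash G(\A_k)$ with the compact abelian group
$\A_k^\times/k^\times(\A_k^\times)^2$. Up to a positive constant, the Fourier
coefficient of $I_{ij}$ at a character $\eta$ of this group is
\[
\int_{G(k)\backslash G(\A_k)}\varphi_i(g)\overline{\varphi_j(g)}\,\eta(\nrd g)\,dg .
\]
It vanishes unless $\sigma_{i,k}\otimes\eta\cong\sigma_{j,k}$. By Lemma
\ref{lem:bc} this requires $i=j$ and $\eta=1$. So $I_{ij}=0$ for $i\neq j$, and
$I_{ii}$ is a positive constant. Now take $g=1$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:transfer}}]
Take $\sigma_1,\dots,\sigma_n$ as in Lemma \ref{lem:restrict}, with $n=n(T)$. For
a smooth vector $\xi\in J$, let $\varphi_{i,\xi}\in\sigma_i'$ be the form with
component $\xi$ at $w_0$ and components $e_w$ at the finite places. Let
$r_i(\xi)$ be its restriction to $G(k_{w_0})=\PGL_2(\C)$. The form
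$\varphi_{i,\xi}$ is left invariant under $G(k)$ and right invariant at the real
places, and $\Gamma\subset K$. Therefore
\[
r_i(\xi)(\gamma g)=\chi_T(\gamma)\,r_i(\xi)(g)\qquad\text{for }\gamma\in\Gamma .
\]
Thus $r_i$ is an intertwining map from $J$ to $L^2(\Gamma\backslash\PGL_2(\C),\chi_T)$.

Suppose $\sum c_ir_i=0$, and fix a nonzero $\xi$ which is finite under a maximal
compact subgroup. The pullback of $\sum c_i\varphi_{i,\xi}$ to $G^1(\A_k)$
vanishes on $G^1(k)G^1(k_{w_0})$, which is dense by strong approximation. By Lemma
\ref{lem:restrict} all the $c_i$ are zero. So $J$ occurs at least $n$ times in
$L^2(\Gamma\backslash\PGL_2(\C),\chi_T)$, and Matsushima's formula
\cite[Chap.~VII]{BW} gives the theorem.
\end{proof}

\section{Mass and a dihedral correction term}
\label{sec:mass}

We now bound $n(T)$ from below. If $\sigma$ and $\sigma\otimes\eta$ both lie in
$\cA(T)$, then $\eta^2=1$ and $\eta$ is unramified at all finite primes outside
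$T$. There are at most $2^{\#T}t$ such $\eta$. Hence
\begin{equation}
\label{eq:twists}
n(T)\geq\frac{\#\cA(T)-E(T)}{2^{\#T}\,t}.
\end{equation}

\subsection{Mass}

Let $B$ be the quaternion algebra over $F$ which is ramified at $S$, at the real
places other than $v_0$, and also at $v_0$ if $d+\#S$ is even. We call the case
where $B$ ramifies at $v_0$ \textsf{definite}, and the other case
\textsf{indefinite}. Since $A$ is a division algebra we do not have
$(F,S)=(\Q,\emptyset)$, and so $B$ is a division algebra.

Let $H$ be the adjoint group with $H(F)=B^\times/F^\times$, and let $H(F)_+$ be
the subgroup of elements of totally positive reduced norm. Let $U=\prod_\p U_\p$,
where $U_\p=H(F_\p)$ for $\p\in S$, and $U_\p$ is the image of the local unit
group of a fixed maximal order otherwise. Choose representatives $g_i$ for
$H(F)_+\backslash H(\A_{F,\mathrm{f}})/U$ and put
\[
\Lambda_i=H(F)_+\cap g_iUg_i^{-1}.
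\]
In the definite case the $\Lambda_i$ are finite subgroups of $\operatorname{SO}_3$.
In the indefinite case they are cocompact congruence Fuchsian groups, and by
strong approximation there are at most $t$ of them. We then write $2\pi a_i$ for
the coarea of $\Lambda_i$. We have
\begin{equation}
\label{eq:mass}
\sum_i\frac1{\#\Lambda_i}=M\quad\text{(definite case)},\qquad
\sum_i a_i=2M\quad\text{(indefinite case)}.
\end{equation}
Indeed, for $B^\times$ and the unit group of a maximal order, the formulas of
Eichler and Shimizu \cite[Chaps.~IV, V]{Vi} give the totals $2^{\#S}h(F)M$ and
$2^{\#S+1}h(F)M$. Passing to the adjoint group divides these by $h(F)$. Enlarging
the level at $S$ divides them by $2^{\#S}$.

\subsection{Counting the forms}

Let $\p\in T$ and $q=\Nm\p$. We define an irreducible self-dual representation
$\tau_\p$ of $\PGL_2(\F_q)$. If $q\equiv1\pmod4$, it is the principal series
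representation, of dimension $q+1$, attached to a character of order $4$ of the
split torus. If $q\equiv3\pmod4$, it is the cuspidal representation, of dimension
$q-1$, attached to a character of order $4$ of the nonsplit torus. The character
table shows that
\begin{equation}
\label{eq:char}
|\tr\tau_\p(x)|\leq2\qquad\text{for }1\neq x\in\PGL_2(\F_q).
\end{equation}
Inflate $\tau_\p$ to $U_\p$. By the depth-zero case of the local Langlands
correspondence \cite{BH}, an irreducible representation of $\PGL_2(F_\p)$ contains
$\tau_\p$ if and only if it is as in Definition \ref{def:family}\eqref{fam3}. It
then contains $\tau_\p$ exactly once.

Let $\tau=\bigotimes_{\p\in T}\tau_\p$. This is a representation of $U$, and so of
each $\Lambda_i$. Decomposing the automorphic forms on $H$ of type $\tau$ and
applying the Jacquet--Langlands correspondence gives
\begin{align}
\label{eq:def}
\sum_i\dim\tau^{\Lambda_i}&=\#\cA(T)+t'&&\text{(definite case)},\\
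\label{eq:indef}
\sum_i\dim H^1(\Lambda_i,\tau)&=2\,\#\cA(T)&&\text{(indefinite case)}.
\end{align}
Here $t'$ counts one-dimensional automorphic representations. Thus $t'\leq t$ if
$T=\emptyset$, and $t'=0$ otherwise.

\begin{proposition}
\label{prop:count}
\begin{enumerate}[\upshape (a)]
\item\label{count1} We have $\#\cA(\emptyset)\geq\frac3{32}M-t$.
\item\label{count2} If $N^{1/2}\geq200\,d^22^d$, then $\#\cA(T)\geq\frac12M\dim\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{count1}: In the definite case \eqref{eq:mass} and \eqref{eq:def} give
$\#\cA(\emptyset)\geq M-t$. In the indefinite case $\#\cA(\emptyset)$ is the sum of
the genera of the $\Lambda_i$. A congruence Fuchsian group of coarea $2\pi a$ has
genus at least $\frac3{64}a-1$, by Zograf's inequality and the bound
$\lambda_1\geq3/16$; see \cite{Zo} and \cite[Lemma 1.1]{Vo}. Now sum over $i$.

\eqref{count2}: Let $\gamma\neq1$ be an element of finite order in $\Lambda_i$, and
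put $u=(\trd\gamma)^2/\nrd\gamma-4$. Then $u=\zeta+\zeta^{-1}-2$ for a root of
unity $\zeta\neq1$. So $u$ is a nonzero integer of $F$ with $|\Nm u|\leq4^d$. If
the image of $\gamma$ in $\PGL_2(\F_q)$ at $\p\in T$ is trivial, then $\p\mid u$.
At the other primes of $T$, \eqref{eq:char} gives
$|\tr\tau_\p(\gamma)|\leq q^{-1/2}\dim\tau_\p$. Hence
\[
|\tr\tau(\gamma)|\leq\epsilon\dim\tau,\qquad\text{where}\quad
\epsilon:=2^dN^{-1/2}\leq\frac1{200d^2}.
\]

The order $m$ of $\gamma$ satisfies $\phi(m)\leq2d$, so $m\leq8d^2$. In the definite
case it follows that $\#\Lambda_i\leq60d^2$. Averaging the character gives
\[
\dim\tau^{\Lambda_i}\geq(1-60d^2\epsilon)\frac{\dim\tau}{\#\Lambda_i}
\geq\frac{\dim\tau}{2\,\#\Lambda_i}.
\]

In the indefinite case let $\Lambda_i$ have genus $g$, and let $C_1,\dots,C_r$
represent its conjugacy classes of maximal finite subgroups, of orders
$m_1,\dots,m_r$. The Euler characteristic with coefficients in $\tau$ gives
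\begin{align*}
\dim H^1(\Lambda_i,\tau)&\geq(2g-2)\dim\tau+\sum_j\big(\dim\tau-\dim\tau^{C_j}\big)\\
&\geq\Big(a_i-\epsilon\sum_j(1-1/m_j)\Big)\dim\tau .
\end{align*}
Since $a_i\geq1/42$, we have $\sum_j(1-1/m_j)\leq a_i+2\leq85a_i$. So
$\dim H^1(\Lambda_i,\tau)\geq\frac12a_i\dim\tau$. In both cases we conclude by
\eqref{eq:mass}, \eqref{eq:def}, and \eqref{eq:indef}.
\end{proof}

\subsection{The dihedral term}

Let $h_T$ be the largest class number of a totally imaginary quadratic extension
$L/F$ which is unramified at all finite primes outside $T$. Put $h_T=0$ if there is
no such extension. Note that $\Delta_L\leq\Delta^2N$ for every such $L$.

\begin{proposition}
\label{prop:dihedral}
If $S\neq\emptyset$, then $E(T)=0$. In general $E(T)\leq2^{d+1}4^{\#T}h_T$.
\end{proposition}

\begin{proof}
A dihedral $\sigma\in\cA(T)$ is automorphically induced from a Hecke character
$\theta$ of a quadratic extension $L/F$ \cite{LL}. Its local parameters have zero
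monodromy, so $S=\emptyset$.

The condition at the real places says that $L$ is totally imaginary and that each
archimedean component of $\theta$ is $(z/|z|)^{\pm1}$. At the finite primes outside
$T$, both $L/F$ and $\theta$ are unramified. At $\p\in T$, Definition
\ref{def:family}\eqref{fam3} leaves at most two possibilities for the restriction of
$\theta$ to the units of $L\otimes_FF_\p$. Finally, $\sigma$ has trivial central
character, so $\theta$ restricts on $\A_F^\times$ to the quadratic character of $L/F$.

Two characters $\theta$ with the same local data differ by a character of the
cokernel of $\Cl(F)\to\Cl(L)$. The kernel of this map has order at most $2$
\cite[Thm.~10.3]{Wa}. So each $L$ gives at most $2^{d+\#T}\cdot2h(L)/h(F)$
representations. If two of the fields $L$ ramify at the same primes, then their
quadratic characters differ by a character of $\Cl(F)$. So there are at most
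$2^{\#T}h(F)$ fields $L$.
\end{proof}

\section{Class number bounds}
\label{sec:class}

We compare $h_T$ and $t$ with the mass. As in Borel \cite{Bo} and Chinburg--Friedman
\cite{CF}, we combine an upper bound for the residue of a zeta function with lower
bounds for regulators and discriminants. The trivial bound $\zeta_F(s)\leq\zeta(s)^d$
is too weak for this. We use instead that many primes of small norm force a large
discriminant, a principle developed by Tsfasman and Vl\u{a}du\c{t} \cite{TV}.

In this section $\Gamma(\cdot)$ is the gamma function, $\psi$ is its logarithmic
derivative, and
\[
s=1.01 .
\]
Zimmert \cite[Satz 3]{Zi} proved that for each $x>0$ there is a $c(x)>0$ such that
\[
R(F)\geq c(x)\Big(\tfrac12\Gamma(1+x)\exp\big(-(1+x)\psi(\tfrac{1+x}2)\big)\Big)^d
\]
for all totally real fields $F$. For $x=1/10$ the base exceeds $3.2$. Odlyzko
\cite{Od} proved that $\Delta^{1/d}\geq60+o(1)$ as $d\to\infty$. Thus
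\begin{equation}
\label{eq:ZO}
R(F)\gg e^{1.16d}\qquad\text{and}\qquad\Delta\gg e^{4.07d}.
\end{equation}

Let $\kappa_L$ be the residue of $\zeta_L$ at $1$.

\begin{lemma}
\label{lem:zeta}
\begin{enumerate}[\upshape (a)]
\item\label{zeta1} For every number field $L$ we have
$\kappa_L\leq\Delta_L^{0.005}\zeta_L(s)$.
\item\label{zeta2} We have $\zeta_F(s)^2/\zeta_F(2)\ll\Delta^{0.475}e^{-0.82d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
\xi_L(x)=x(x-1)\Delta_L^{x/2}\big(\pi^{-x/2}\Gamma(x/2)\big)^{r_1}
\big((2\pi)^{-x}\Gamma(x)\big)^{r_2}\zeta_L(x).
\]
For real $x>1$, the logarithmic derivative $\xi_L'(x)/\xi_L(x)$ is the sum of
$\operatorname{Re}(x-\rho)^{-1}$ over the nontrivial zeros $\rho$ \cite{St}, so it
is positive. Hence $\xi_L(1)\leq\xi_L(s)$. Both gamma factors decrease on $[1,2]$,
and $s(s-1)<1$. This gives \eqref{zeta1}.

We have $\frac12\big(\log\pi-\psi(s/2)\big)>1.54$. So the positivity of
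$\xi_F'(s)/\xi_F(s)$ gives
\begin{equation}
\label{eq:stark}
\sum_\p\frac{\log\Nm\p}{(\Nm\p)^s-1}\leq\tfrac12\log\Delta-1.54d+101 .
\end{equation}
For a prime power $q$ put
\[
f(q)=-2\log(1-q^{-s})+\log(1-q^{-2})-0.95\,\frac{\log q}{q^s-1}.
\]
For $q\geq9$ we have $f(q)\leq(2-0.95\log q)/(q^s-1)<0$. Direct evaluation gives
\[
f(2)<0.44,\quad f(3)<0.17,\quad f(4)<0.08,\quad f(5)<0.03,\quad f(7)<0,\quad f(8)<0.
\]
At most $d$ primes of $F$ lie above each of $2$, $3$, and $5$. Hence
$\sum_\p f(\Nm\p)\leq0.64d$. Adding $0.95$ times \eqref{eq:stark}, we obtain
\[
\log\big(\zeta_F(s)^2/\zeta_F(2)\big)\leq0.475\log\Delta-(1.463-0.64)d+96,
\]
which proves \eqref{zeta2}.
\end{proof}

\begin{theorem}
\label{thm:class}
\begin{enumerate}[\upshape (a)]
\item\label{class1} For every admissible $T$ we have
$E(T)\ll\Delta^{-0.015}N^{-1/4}M\dim\tau$.
\item\label{class2} We have $M/t\gg(\Delta D)^{1/25}$.
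\end{enumerate}
\end{theorem}

\begin{proof}
\eqref{class1}: By Proposition \ref{prop:dihedral} we may assume that $S=\emptyset$
and that $h_T=h(L)$ for a field $L$ as in the definition of $h_T$. The class number
formula reads
\[
h(L)=\frac{w(L)\,\Delta_L^{1/2}\,\kappa_L}{(2\pi)^dR(L)},
\]
where $w(L)\leq8d^2$ is the number of roots of unity in $L$. We have
$R(L)\geq2^{d-2}R(F)$ \cite[Prop.~4.16]{Wa}, $\Delta_L\leq\Delta^2N$, and
$\zeta_L(s)\leq\zeta_F(s)^2$. By Lemma \ref{lem:zeta} and \eqref{eq:ZO},
\begin{align*}
\frac{2^dh(L)}{M}
&\ll\frac{d^2(2\pi)^d\,\Delta^{1.01}N^{0.505}}{R(F)\,\Delta^{3/2}}
\cdot\frac{\zeta_F(s)^2}{\zeta_F(2)}\\
&\ll d^2e^{(1.84-1.16-0.82)d}\,\Delta^{-0.015}N^{0.505}
\ll\Delta^{-0.015}N^{0.505}.
\end{align*}
For $q\geq400$ we have $4q^{0.505}\leq(q-1)q^{-1/4}$. Hence
$4^{\#T}N^{0.505}\leq N^{-1/4}\dim\tau$. Now apply Proposition \ref{prop:dihedral}.

\eqref{class2}: The class number formula for $F$ gives
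\[
t\leq\#\Cl^+(F)\leq2^{d-1}h(F)=\kappa_F\Delta^{1/2}/R(F).
\]
Since $\zeta_F(2)\geq1$, Lemma \ref{lem:zeta}\eqref{zeta2} gives
$\zeta_F(s)/\zeta_F(2)\ll\Delta^{0.2375}e^{-0.41d}$. Put
$\Phi=\prod_{\p\in S}(\Nm\p-1)/2$. Then
\begin{equation}
\label{eq:Mt}
\frac Mt\geq\frac{\Delta\,\zeta_F(2)R(F)}{(2\pi)^{2d}\kappa_F}\,\Phi
\gg\Delta^{0.7575}e^{(0.41+1.16-3.68)d}\,\Phi .
\end{equation}
For $q\geq4$ we have $(q-1)/2\geq q^{1/25}$. There are at most $d$ primes of norm $2$
and at most $d$ of norm $3$, so
\[
\Phi\geq D^{1/25}\big(2^{26/25}3^{1/25}\big)^{-d}\geq D^{1/25}e^{-0.77d}.
\]
Thus $M/t\gg\Delta^{0.7575}e^{-2.88d}D^{1/25}$. By \eqref{eq:ZO} we have
$e^{2.88d}\ll\Delta^{0.71}$, and the result follows.
\end{proof}

\section{The main theorem}
\label{sec:main}

\subsection{The main theorem for trivial coefficients}
\label{sec:main1}

Take $T=\emptyset$. Theorem \ref{thm:transfer}, inequality \eqref{eq:twists}, and
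Proposition \ref{prop:count}\eqref{count1} give \eqref{eq:outline} with
$E=E(\emptyset)$. By Proposition \ref{prop:dihedral} and Theorem
\ref{thm:class}\eqref{class1}, there is an absolute constant $\Delta_0$ such that
$E\leq\frac3{64}M$ whenever $S\neq\emptyset$ or $\Delta\geq\Delta_0$. In these cases
\[
b_1(\Gamma)\geq\frac{3M}{64t}-1\geq c\,(\Delta D)^{1/25}-1
\]
by Theorem \ref{thm:class}\eqref{class2}. In the remaining cases $\Delta D<\Delta_0$,
and the inequality is trivial once $c\leq\Delta_0^{-1/25}$. This proves Main Theorem
\ref{main}\eqref{main1}.

\subsection{The main theorem for twisted coefficients}

Now let $T$ be the largest admissible set. Below, $C_1,C_2,\dots$ are absolute
constants.

We first bound $V$. The dyadic part of the relative discriminant of $k/F$ divides $8$,
and its odd part is squarefree. An odd prime which divides it lies in $S\cup T$ or has
norm less than $400$. Hence $\Delta_k\leq C_1^d\Delta^2DN$. The volume formula
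\cite{Bo}, \cite[Sect.~11.1]{MR} gives
\[
V=\frac{\Delta_k^{3/2}\zeta_k(2)}{(4\pi^2)^{2d-1}}\prod_{w\in\Ram_f(A)}(\Nm w-1)
\leq\Delta_k^{3/2}D^2 .
\]
By \eqref{eq:ZO}, $C_1^d$ is $\ll$ a fixed power of $\Delta$. Therefore
\begin{equation}
\label{eq:vol}
V\ll(\Delta D)^{C_2}N^{3/2}.
\end{equation}

Choose $C_3$ so large that $N\geq C_3^d$ implies both $N^{1/2}\geq200d^22^d$ and
$E(T)\leq\frac14M\dim\tau$. This is possible by Theorem \ref{thm:class}\eqref{class1}.

Suppose that $N\geq C_3^d$, and take $\chi=\chi_T$. We have
$\dim\tau\geq2^{\#T}N^{1/2}$. By Theorem \ref{thm:transfer}, inequality
\eqref{eq:twists}, Proposition \ref{prop:count}\eqref{count2}, and Theorem
\ref{thm:class}\eqref{class2},
\begin{equation}
\label{eq:twisted}
\dim H^1\big(\Gamma,\C(\chi)\big)\geq\frac{M\dim\tau}{4\cdot2^{\#T}t}
\gg(\Delta D)^{1/25}N^{1/2}.
\end{equation}
By \eqref{eq:vol} this is $\gg V^\beta$ for a small absolute $\beta>0$.

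Suppose instead that $N<C_3^d$. Then \eqref{eq:ZO} and \eqref{eq:vol} give
$V\ll(\Delta D)^{C_4}$. We take $\chi=1$ and apply Section \ref{sec:main1}. After
decreasing $c$ and $\beta$ we have $\dim H^1(\Gamma,\C(\chi))\geq cV^\beta-1$ in both
cases.

Finally, let $\Z(\chi)$ be $\Z$ with $\Gamma$ acting by $\chi$. Its reduction modulo
$2$ is the trivial module $\F_2$, so $H^1(\Gamma,\Z(\chi))\otimes\F_2$ injects into
$H^1(\Gamma,\F_2)$. The group $H^1(\Gamma,\Z(\chi))$ is finitely generated, of rank
$\dim H^1(\Gamma,\C(\chi))$. Hence $\dim H_1(\Gamma,\F_2)\geq\dim H^1(\Gamma,\C(\chi))$.
This proves Main Theorem \ref{main}\eqref{main2}.

\begin{remark}
Fix $F$ and $S$, and let $k$ vary. Then $V$ has the order of $N^{3/2}$. For any
$\varepsilon>0$ and all large $N$, the middle term of \eqref{eq:twisted} is at least
$N^{1-\varepsilon}$. So in such a family $\beta$ can be any number less than $2/3$,
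with $c$ depending on $F$, $S$, and $\beta$.
\end{remark}

\section{Deducing Theorem \ref{thm:spheres} from Main Theorem \ref{main}}
\label{sec:deduce}

\begin{lemma}
\label{lem:symmetric}
Let $Y$ be a closed orientable arithmetic hyperbolic $3$-manifold. Its class is
symmetric in each of the following cases:
\begin{enumerate}[\upshape (a)]
\item\label{sym1} $Y$ contains an immersed closed totally geodesic surface;
\item\label{sym2} $Y$ admits an orientation-reversing isometry;
\item\label{sym3} $Y$ is an integral homology sphere and $k$ has a subfield of index $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Gamma=\pi_1(Y)$.

\eqref{sym1}: By \cite[Thm.~9.5.4]{MR}, $k$ has a subfield $F$ of index $2$, and $A$ is
obtained by extension of scalars from a quaternion algebra over $F$.

\eqref{sym2}: The group $\Gamma$ is conjugate in $\PGL_2(\C)$ to its complex conjugate.
So complex conjugation preserves $k\subset\C$, acts on it nontrivially, and preserves
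the isomorphism class of $A$.

\eqref{sym3}: Here $\Ram_f(A)$ is empty; cf.\ \cite{LLR}. Indeed, for $w\in\Ram_f(A)$ the
group $A_w^\times/k_w^\times$ is prosolvable, so it cannot contain the nontrivial perfect
group $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:spheres}}]
In \eqref{sph1} and \eqref{sph2} we have $H_1(\Gamma,\F_2)=0$, so the trace field is the
invariant trace field $k$. The class is symmetric by Lemma \ref{lem:symmetric}. Main
Theorem \ref{main}\eqref{main2} gives $V\leq c^{-1/\beta}$. The class contains a lattice
of covolume $V$, and there are only finitely many conjugacy classes of arithmetic
lattices of bounded covolume \cite{Bo}. This proves \eqref{sph1} and \eqref{sph2}.

In \eqref{sph3} we have $b_1(\Gamma)=0$, so Main Theorem \ref{main}\eqref{main1} gives
$\Delta D\leq c^{-25}$. By Hermite's theorem this leaves finitely many pairs $(F,S)$.
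Since $[k:\Q]=2d$, the degree of $k$ is bounded.
\end{proof}

\end{document}
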